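\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Percolation of both signs in the Ising model on $\Z^d$:\\ above $T_c$ for $d\geq3$ and across $T_c$ for $d\geq4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the nearest-neighbor Ising model on $\Z^d$ with inverse temperature $\beta$ and external field $h$, and let $\beta_c$ be the critical inverse temperature. We prove that for every $d\geq3$ and every $\beta\in[0,\beta_c)$, an infinite $+$cluster and an infinite $-$cluster coexist when $|h|$ is small. This answers a question of Jiang and Lang, who treated triangular-type lattices, and our proof covers their lattice $\mathbb{T}\times\Z$ as well. For every $d\geq4$ we prove that coexistence persists at $\beta_c$ and on an interval beyond it, so that the minority spins percolate just below the critical temperature. This was previously known for $d\geq8$.
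\end{abstract}

\section{Introduction and main results}

For the Ising model on the square lattice, infinite clusters of opposite signs never coexist \cite{CNPR76,Hig93}. In every dimension $d\geq3$, on the other hand, they are expected to coexist throughout the high temperature phase and even slightly below the critical temperature (see \cite{ABL87}, and \cite{ZCLFD26} for recent simulations on $\Z^3$).

Campanino and Russo \cite{CR85} proved that the site percolation threshold of $\Z^3$ is less than $1/2$, and deduced coexistence on $\Z^3$ for small $\beta$ and $|h|$. Jiang and Lang \cite{JL25} reached all $\beta<\beta_c$ on $\mathbb{T}\times\Z$, where $\mathbb{T}$ is the triangular lattice, and on related graphs. Their proof starts from the self-matching property of $\mathbb{T}$, and they left the cubic lattice open \cite[Remark 3]{JL25}. Coexistence for some $\beta>\beta_c$ was proved for large $d$ by Aizenman, Bricmont and Lebowitz \cite{ABL87}. The best result of this kind that we know of is again due to Jiang and Lang \cite{JL26}, and holds for $d\geq8$. It shows more, namely that the minority spins dominate a supercritical independent percolation. With nonrigorous numerical values of the critical points their method would reach $d\geq5$, and they expect such a domination to fail for $d=3,4$. In this paper we prove coexistence for all $\beta<\beta_c$ when $d\geq3$, and up to and beyond $\beta_c$ when $d\geq4$. No numerical input is used.

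Let $S\subset\Z^d\setminus\{0\}$ be a finite symmetric set containing the unit coordinate vectors. Let $\G$ be the graph on $\Z^d$ in which $x\sim y$ if $x-y\in S$, and let $D:=|S|$ be its degree. The nearest-neighbor lattice $\Z^d$ and $\mathbb{T}\times\Z$ are both of this form. For finite $\Lambda\subset\Z^d$, boundary conditions $\eta\in\{-1,0,+1\}^{\Z^d\setminus\Lambda}$ and $\mathbf h\in\mathbb{R}^\Lambda$, the Ising measure on $\{-1,+1\}^\Lambda$ is
\[
P^\eta_{\Lambda,\beta,\mathbf h}(\sigma)\propto\exp\Big[\beta\sum_{\{x,y\}\subset\Lambda,\,x\sim y}\sigma_x\sigma_y+\beta\sum_{x\in\Lambda,\,y\notin\Lambda,\,x\sim y}\sigma_x\eta_y+\sum_{x\in\Lambda}h_x\sigma_x\Big].
\]
We write $P_{\beta,h}$ for the \emph{minus phase}, that is, the limit as $\Lambda\uparrow\Z^d$ with $\eta\equiv-1$ and $\mathbf h\equiv h$. We write $P^0_\beta$ for the limit with free boundary conditions $\eta\equiv0$ and $\mathbf h\equiv0$. When $\beta<\beta_c(\G)$, the Gibbs measure is unique for each $h$. A $+$cluster is a connected component of the subgraph of $\G$ induced by the $+$ spins, and $-$clusters are defined in the same way. Set
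\[
h_c(\beta):=-\inf\{h\in\mathbb{R}:P_{\beta,h}(0\text{ lies in an infinite $+$cluster})>0\}.
\]
This number is finite, by comparison with independent percolation for large $|h|$. Our main results are the following.

\begin{theorem}\label{thm1}
Let $d\geq3$ and let $\G$ be as above, for instance $\G=\Z^3$. Then $h_c(\beta)>0$ for each $\beta\in[0,\beta_c(\G))$. Whenever $|h|<h_c(\beta)$, $P_{\beta,h}$ almost surely there is exactly one infinite $+$cluster and exactly one infinite $-$cluster.
\end{theorem}

\begin{theorem}\label{thm2}
Let $\G$ be the nearest-neighbor lattice $\Z^d$ with $d\geq4$. There exists $\epsilon_d>0$ such that $h_c(\beta)>0$ for each $\beta\in[0,\beta_c(\Z^d)+\epsilon_d)$. For such $\beta$ and $|h|<h_c(\beta)$, under every translation invariant Gibbs measure there is almost surely exactly one infinite $+$cluster and exactly one infinite $-$cluster.
\end{theorem}

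\begin{remark}
Taking $\G=\mathbb{T}\times\Z$ in Theorem \ref{thm1} gives Theorem 1.1 of \cite{JL25}. Taking $h=0$ in Theorem \ref{thm2} shows that the $+$ spins percolate in the minus phase for $\beta\in(\beta_c,\beta_c+\epsilon_d)$. In the Edwards--Sokal coupling these spins lie in finite FK clusters, so the complement of the infinite FK-Ising cluster percolates too.
\end{remark}

\begin{remark}
One case of the conjectured picture is not settled here: $d=3$ with $\beta\geq\beta_c$. By Theorem \ref{thm1} and Lemma \ref{lem:lip}, $h_c(\beta_c)\geq0$ on $\Z^3$, and the conclusion of Theorem \ref{thm2} holds on $\Z^3$ if and only if this inequality is strict. Our proof of Theorem \ref{thm2} relies on the Gaussian behavior of the critical model, which is not expected when $d=3$.
\end{remark}

Both proofs explore a cluster and use the fact that its boundary has the opposite sign. For Theorem \ref{thm1}, we replace the triangular layer of \cite{JL25} by a random surface. If the $-$cluster of the top face of a cube stays away from the bottom face, then it is wrapped in a surface each of whose unit squares has a corner on the boundary of the cluster. That corner has spin $+$, and so it serves as a diagonal of the square for $+$ paths. The surface thus behaves like a triangulation, and spin-flip symmetry produces a long $+$ path. The boundary also exerts a positive field, which pays for deleting a small density of vertices. Above $T_c$, this deletion can be traded for a negative external field.

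For Theorem \ref{thm2}, we work at $\beta_c$ in a small negative field. A large finite $+$cluster induces a negative magnetization around itself. We show that on a well chosen scale $\ell$ this magnetization is at least of order $1/\ell$ when $d\geq5$, and much larger than $1/\ell$ when $d=4$. In both cases it far exceeds the size $\ell^{-(d-2)/2}$ of the fluctuations allowed by the infrared bound, and a Peierls-type estimate excludes a whole circuit of such blocks.

Several ingredients are borrowed. Trading one parameter for another by a differential inequality goes back to Aizenman and Grimmett \cite{AG91}. Proposition \ref{prop:thin} is a variant of \cite[Proposition 4]{JL25}, and the idea of absorbing a boundary term in its proof comes from there. The parity argument in Lemma \ref{lem:hex} is the classical one for the game of Hex \cite{Gal79}. The use of the magnetization induced by a cluster boundary originates in \cite{CNPR76,BLM87}, and the analogue of Theorem \ref{thm2} for the Gaussian free field was proved by different means in \cite{DPR18}. The binary trees of Section \ref{sec:crit} are a standard renormalization device, which we use in the manner of R\'ath \cite{Rat15}.

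Section \ref{sec:com} collects comparison inequalities. Section \ref{sec:cross} contains the surface argument, and Section \ref{sec:crit} the estimates at $\beta_c$. The theorems are proved in Section \ref{sec:pf}. The Appendix derives an inequality from the Lee--Yang theorem.

\section{Some comparison and correlation inequalities}\label{sec:com}

We write $|x|$ for the $\ell^\infty$ norm, and $\partial\Lambda$ for the set of vertices outside $\Lambda$ with a neighbor in $\Lambda$. Expectations are denoted by $\langle\cdot\rangle$ and covariances by $\langle\cdot\,;\cdot\rangle$. For $Y\subset\Z^d$, let $\sigma^Y$ be the configuration obtained from $\sigma$ by setting all spins in $Y$ to $-1$. A \emph{$p$-random subset} of a set contains each element independently with probability $p$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $\G$ and $\beta$ and may change from line to line.

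We use freely the FKG and GKS inequalities, the Markov property, and monotonicity in fields and boundary conditions \cite{FV18}. We also use finite energy: when the fields are bounded, each spin takes each value with conditional probability bounded away from zero. Let $G(x):=\langle\sigma_0\sigma_x\rangle^0_\beta$ and $\chi:=\sum_xG(x)$. Recall that $\chi<\infty$ for $\beta<\beta_c$ \cite{ABF87}.

\begin{proposition}[\cite{DSS23}]\label{prop:dss}
For all finite $\Lambda$, all $\eta$, all $\mathbf h\in\mathbb{R}^\Lambda$ and all $x,y\in\Lambda$,
\[0\leq\langle\sigma_x;\sigma_y\rangle^\eta_{\Lambda,\beta,\mathbf h}\leq G(x-y).\]
\end{proposition}
\begin{proof}
Ding, Song and Sun \cite{DSS23} proved that for a ferromagnet on a finite graph with arbitrary real fields, $\langle\sigma_x;\sigma_y\rangle$ is at most the zero-field value of $\langle\sigma_x\sigma_y\rangle$. Absorb $\eta$ into the field and use GKS. The lower bound is FKG.
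\end{proof}

\begin{lemma}\label{lem:lip}
For all $\beta,\beta'\geq0$, we have $|h_c(\beta)-h_c(\beta')|\leq D|\beta-\beta'|$.
\end{lemma}
\begin{proof}
Let $h'=h+D|\beta-\beta'|$. If $\sigma\geq\tau$, then $\beta'\sum_{y\sim x}\sigma_y+h'\geq\beta\sum_{y\sim x}\tau_y+h$ for each $x$. By Holley's criterion, $P_{\beta',h'}$ stochastically dominates $P_{\beta,h}$. Now exchange the roles of $\beta$ and $\beta'$.
\end{proof}

\begin{lemma}\label{lem:nbr}
Let $\beta>0$ and consider $P^\eta_{\Lambda,\beta,\mathbf h}$ with $\max_z|h_z|\leq1$. For neighbors $x,y\in\Lambda$ and increasing $f$, we have $\langle\sigma_x;f\rangle\leq C\langle\sigma_y;f\rangle$.
\end{lemma}
\begin{proof}
The conditional mean of $\sigma_y$ given all other spins is $\psi:=\tanh(h_y+\beta\sum_{z\sim y}\sigma_z)$, where $\sigma_z=\eta_z$ off $\Lambda$. The conditional covariance of $\sigma_y$ and $f$ is nonnegative, so $\langle\sigma_y;f\rangle\geq\langle\psi;f\rangle$. With $c=\beta/\cosh^2(1+D\beta)$, the function $\psi-c\sigma_x$ is increasing. Hence $\langle\psi;f\rangle\geq c\langle\sigma_x;f\rangle$ by FKG.
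\end{proof}

Our next result says that a positive field on a set outweighs a sparse random pinning near that set. Let $\Pi\subset\Lambda$ be finite, and let $V$ be the set of vertices joined to $\Pi$ by a path in $\Lambda$ of length at most $2$. For $Z\subset V$ and $t\in[0,1]$, let $\nu_{t,Z}$ be the Ising measure on $\Lambda$ with free boundary conditions and field $t\mathbf 1_\Pi$, conditioned on $\sigma_Z\equiv-1$.

\begin{proposition}\label{prop:pin}
For each $\beta>0$ there exists $q=q(\beta,D)\in(0,1/2)$ with the following property. For all $\Pi\subset\Lambda$, if $Z$ is a $q$-random subset of $V$, then $\E\,\nu_{1,Z}(f)\geq\nu_{0,\emptyset}(f)$ for each increasing $f$.
\end{proposition}
\begin{proof}
Let $\Phi(t):=\E\,\nu_{t,Z}(f)$, where now $Z$ is a $qt$-random subset of $V$. Then
\begin{equation}\label{eq:Phi}
\Phi'(t)=\sum_{y\in\Pi}\E\langle\sigma_y;f\rangle_{t,Z}-q\sum_{x\in V}\E\big[\nu_{t,Z\setminus\{x\}}(f)-\nu_{t,Z\cup\{x\}}(f)\big].
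\end{equation}
For $x\in V$, fix a path $N$ in $\Lambda$ with at most three vertices from $x$ to some $y(x)\in\Pi$, and let $Z':=Z\setminus N$. By monotonicity, the bracket in \eqref{eq:Phi} is at most
\[
\nu_{t,Z'}(f)-\nu_{t,Z'\cup N}(f)=\frac{-\langle\mathbf 1_{\{\sigma_N\equiv-1\}};f\rangle_{t,Z'}}{\nu_{t,Z'}(\sigma_N\equiv-1)}\leq C\sum_{z\in N}\langle\sigma_z;f\rangle_{t,Z'}\leq C\langle\sigma_{y(x)};f\rangle_{t,Z'}.
\]
The first inequality uses finite energy and FKG, since $\mathbf 1_{\{\sigma_N\equiv-1\}}+\frac12\sum_{z\in N}\sigma_z$ is increasing. The second is Lemma \ref{lem:nbr} applied along $N$.

The event $\{Z=Z'\}$ is independent of $Z'$ and has probability at least $1/8$. All covariances above are nonnegative, so $\E\langle\sigma_{y(x)};f\rangle_{t,Z'}\leq8\,\E\langle\sigma_{y(x)};f\rangle_{t,Z}$. Each $y\in\Pi$ equals $y(x)$ for at most $(D+1)^2$ vertices $x$. Therefore $\Phi'\geq0$ if $q$ is small enough, and $\Phi(1)\geq\Phi(0)$ is the claim.
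\end{proof}

Above the critical temperature there is also a comparison in the opposite direction.

\begin{proposition}\label{prop:thin}
For each $\beta\in[0,\beta_c)$ there exists $c_0>0$ with the following property. Let $\eps\in(0,1/2]$ and let $Y$ be an $\eps$-random subset of $\Z^d$. Then for each increasing local function $f$,
\[\E\langle f(\sigma^Y)\rangle_{\beta,0}\leq\langle f\rangle_{\beta,-c_0\eps}.\]
\end{proposition}
\begin{proof}
Let $\nabla_xf(\sigma)$ be the value of $f$ with $\sigma_x$ set to $+1$ minus its value with $\sigma_x$ set to $-1$. We first show that for $|h|\leq1$ and each increasing local $f$,
\begin{equation}\label{eq:diff}
\frac{\partial}{\partial h}\langle f\rangle_{\beta,h}=\sum_x\langle\sigma_x;f\rangle_{\beta,h}\leq C\sum_x\langle\nabla_xf\rangle_{\beta,h}.
\end{equation}
If $f$ depends only on the spins in $\Delta$, then $\|f\|_\infty\sum_{y\in\Delta}\sigma_y-f$ is increasing. By FKG and Proposition \ref{prop:dss}, $0\leq\langle\sigma_x;f\rangle\leq\|f\|_\infty\sum_{y\in\Delta}G(x-y)$ uniformly in the volume and in $h$. Since $\chi<\infty$, the sum $J:=\sum_x\langle\sigma_x;f\rangle_{\beta,h}$ is finite, and the equality in \eqref{eq:diff} follows by dominated convergence.

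Let $Q$ be a box, let $M_Q:=\sum_{x\in Q}\sigma_x$, and let $\psi$ be the conditional mean of $M_Q$ given the spins outside $Q$. The conditional covariance of $M_Q$ and $f$ is at most $|Q|$ times the increase of $f$ when $\sigma_Q$ is changed from all $-$ to all $+$. Changing one spin at a time and using finite energy, we obtain
\[
\langle M_Q;f\rangle\leq C_Q\sum_{x\in Q}\langle\nabla_xf\rangle+\langle\psi;f\rangle,
\]
where $C_Q$ depends only on $\beta$, $D$ and $|Q|$. Flipping a spin of $\partial Q$ changes the effective field by $2\beta$ at no more than $D$ vertices of $Q$. By Proposition \ref{prop:dss}, it changes $\psi$ by at most $2\beta D\chi$. Thus $\beta D\chi\sum_{z\in\partial Q}\sigma_z-\psi$ is increasing, and $\langle\psi;f\rangle\leq\beta D\chi\sum_{z\in\partial Q}\langle\sigma_z;f\rangle$. Summing over all translates of $Q$ gives
\[
|Q|\,J\leq C_Q|Q|\sum_x\langle\nabla_xf\rangle+\beta D\chi\,|\partial Q|\,J .
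\]
Choosing $Q$ so large that $\beta D\chi|\partial Q|\leq|Q|/2$ proves \eqref{eq:diff}.

Now let $f_s(\sigma):=\E f(\sigma^{Y_s})$, where $Y_s$ is an $s$-random subset of $\Z^d$. This function is increasing and local, and
\[
\nabla_xf_s(\sigma)=(1-s)\,\E(\nabla_xf)(\sigma^{Y_s}),\qquad-\partial_sf_s(\sigma)=\sum_x\mathbf 1_{\{\sigma_x=+1\}}\E(\nabla_xf)(\sigma^{Y_s}).
\]
Since $(\nabla_xf)(\sigma^{Y_s})$ does not depend on $\sigma_x$, finite energy and \eqref{eq:diff} give $c_0\in(0,1]$ such that
\[-\partial_s\langle f_s\rangle_{\beta,h}\geq c_0\,\partial_h\langle f_s\rangle_{\beta,h}\qquad\text{for }|h|\leq1.\]
So $s\mapsto\langle f_s\rangle_{\beta,-c_0(\eps-s)}$ is nonincreasing on $[0,\eps]$. Comparing $s=\eps$ with $s=0$ completes the proof.
\end{proof}

\section{A crossing estimate}\label{sec:cross}

Let $\mathcal C_k(x)$ be the set of configurations in which a path of $+$ spins joins $x$ to a vertex $y$ with $|y-x|\geq k$. This is an increasing local event. The goal of this section is the following bound, which holds at every positive value of $\beta$.

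\begin{proposition}\label{prop:cross}
Let $d\geq3$ and $\beta>0$. There exist $\eps\in(0,1/2]$ and $c>0$ such that, if $\sigma$ has law $P^0_\beta$ and $Y$ is an independent $\eps$-random subset of $\Z^d$, then
\[\mathbb{P}\big(\sigma^Y\in\mathcal C_k(0)\big)\geq ck^{-3},\qquad\forall k\geq2.\]
\end{proposition}

We begin with a deterministic lemma. For $n\geq3$, let $Q:=\{0,\dots,n\}^3\times\{0\}^{d-3}$, regarded as a subset of $\mathbb{R}^3$, and let $W:=\{x\in Q:x_3=n\}$ be its top face. Call $A\subset\Z^d$ \emph{shallow} if it contains $W$ and contains no $x\in Q$ with $x_3\leq1$. Let $V_A$ be the set of vertices joined to $\partial A$ by a path in $Q\setminus A$ of length at most $2$. An \emph{$A$-chain} is a sequence in $V_A$ such that
\begin{itemize}
\item any two consecutive vertices are adjacent or have a common neighbor in $\partial A\cap Q$;
\item the first and last vertices are at $\ell^\infty$ distance at least $n-2$.
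\end{itemize}

\begin{lemma}\label{lem:hex}
If $A$ is shallow, then for every assignment of signs to $V_A$ there is an $A$-chain whose vertices all have the same sign.
\end{lemma}
\begin{proof}
Call a unit cube of $[0,n]^3$ \emph{full} if it has a vertex in $A$, and \emph{empty} otherwise. The cubes of the top layer are full and those of the bottom layer are empty. Let $\Sigma$ be the set of unit squares shared by a full cube and an empty cube.

A square of $\Sigma$ has no vertex in $A$. The opposite face of its full cube therefore has one, so the square has a corner $y\in\partial A$. In particular its four corners are in $V_A$. Cut the square into two triangles along the diagonal that does not contain $y$. Any two vertices of one of these triangles are adjacent or have the common neighbor $y$.

We need two parity facts. First, an edge not contained in one of the four walls $\{x_1=0\}$, $\{x_1=n\}$, $\{x_2=0\}$, $\{x_2=n\}$ lies in an even number of triangles. Indeed, a diagonal lies in two triangles, and an edge of the top or bottom face lies in none. Any other such edge is surrounded by a cycle of four cubes, along which the type changes an even number of times.

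Second, let $e_k$ be the edge from $(0,0,k)$ to $(1,0,k)$. It lies in one triangle if $[0,1]^2\times\{k\}\in\Sigma$, and in none otherwise. The column of cubes over $[0,1]^2$ starts empty and ends full, so the first case occurs for an odd number of $k$.

Now change the signs on the walls. Give the sign $+$ to all vertices with $x_1\in\{0,n\}$, and the sign $-$ to all other vertices with $x_2\in\{0,n\}$. Using only edges of triangles, let $L_+$ be the set of vertices joined to $\{x_1=0\}$ by a $+$ path, and $L_-$ the set of vertices joined to $\{x_2=0\}$ by a $-$ path. Suppose that $L_+$ misses $\{x_1=n\}$ and $L_-$ misses $\{x_2=n\}$. Mark the edges of triangles that join $L_+$ to $L_-$.

If a triangle has a marked edge, then its third vertex is in $L_+\cup L_-$, so it has exactly two marked edges. Hence the number of pairs consisting of a triangle and one of its marked edges is even. On the other hand, by our supposition the marked edges contained in the walls are exactly those $e_k$ that lie in a triangle. The two parity facts then show that the number of pairs is odd, a contradiction.

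So there is a $+$ path from $\{x_1=0\}$ to $\{x_1=n\}$, or a $-$ path from $\{x_2=0\}$ to $\{x_2=n\}$. In the first case, take a subpath from $\{x_1=1\}$ to $\{x_1=n-1\}$ along which $0<x_1<n$. Its vertices have sign $+$, so they are not on any wall and their signs were not changed. It is the required chain. The second case is the same.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cross}]
Let $q$ be given by Proposition \ref{prop:pin}, and choose $\eps$ so that
\[\eps':=\eps(1+e^{2D\beta})=\big(q/(D+1)\big)^{D+1}.\]
Let $r_0:=\max_{x\in S}|x|$ and $n:=k+r_0+1$. Let $\sigma$ have the zero-field Ising law with free boundary conditions in a large box $\Lambda_0\supset Q$, and let $p$ be the probability that $\sigma^Y\in\bigcup_{x\in Q}\mathcal C_k(x)$. We will show that $p\geq1/3$. The proposition then follows by letting $\Lambda_0\uparrow\Z^d$ and using translation invariance and a union bound.

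\emph{Step 1: exploration.} Let $Y'$ be an independent copy of $Y$. Call $x\in\Lambda_0$ \emph{active} if $\sigma_x=-1$ and $x\notin Y'$. Let $A$ be the union of $W$ and the set of vertices joined to $\partial W$ by an active path in $\Lambda_0\setminus W$. By spin-flip symmetry, the active vertices have the same law as the $+$ vertices of $\sigma^Y$. So $A$ is shallow with probability at least $1-p$.

From now on we condition on a shallow value of $A$ and on $\sigma_A$. Set $\Lambda:=\Lambda_0\setminus A$ and $\Pi:=\partial A\cap\Lambda_0$, and define $V$ and $\nu_{t,Z}$ as in Proposition \ref{prop:pin}. Note that $V_A\subset V$. The only information about $\Lambda$ in the conditioning is that no vertex of $\Pi$ is active. Hence $\sigma_\Lambda$ has the Ising law with boundary conditions $\sigma_A$, reweighted by a factor $\eps$ for each $-$ spin in $\Pi$. This has two consequences.
\begin{itemize}
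\item[(a)] Given all other spins, a spin in $\Pi$ equals $-1$ with probability at most $\eps e^{2D\beta}$.
\item[(b)] Given $\sigma_\Pi$, the spins in $\Lambda\setminus\Pi$ have the zero-field Ising law with boundary conditions $\sigma_\Pi$ on $\Pi$ and free boundary conditions elsewhere.
\end{itemize}

\emph{Step 2: the defects are sparse.} Let $X:=\{y\in\Pi:\sigma_y=-1\}\cup(Y\cap\Lambda)$. By (a), $X$ is stochastically dominated by an $\eps'$-random set. We claim that $X\cup\partial X$ is dominated by a $q$-random set. To see this, take independent Bernoulli variables $b_{y,x}$ of parameter $q/(D+1)$, indexed by the pairs with $x=y$ or $x\sim y$. The set $\{y:b_{y,x}=1\text{ for all }x\}$ is $\eps'$-random. Together with its boundary, it is contained in $\{x:b_{y,x}=1\text{ for some }y\}$, which includes vertices independently with probability at most $q$.

We can therefore couple $(\sigma_\Pi,Y)$ with a $q$-random subset $Z$ of $V$ in such a way that
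\begin{equation}\label{eq:Z}
(X\cup\partial X)\cap V\subset Z.
\end{equation}
We then sample the spins in $\Lambda\setminus\Pi$ according to (b), independently of $(Y,Z)$ given $\sigma_\Pi$.

\emph{Step 3: comparison with a symmetric measure.} Condition on $\sigma_\Pi$, $Y$, $Z$ and $\sigma_Z$. By \eqref{eq:Z}, all spins in $\Pi\setminus Z$ are $+1$. The spins in $\Lambda\setminus(\Pi\cup Z)$ have a zero-field Ising law whose boundary conditions are at least as large as any that can occur under $\nu_{1,Z}$. So the conditional law of $\sigma^Z$ dominates $\nu_{1,Z}$. Averaging and applying Proposition \ref{prop:pin}, we find that the law of $\sigma^Z$ on $\Lambda$ dominates $\nu_{0,\emptyset}$.

The measure $\nu_{0,\emptyset}$ is invariant under the global spin flip. By Lemma \ref{lem:hex}, it gives probability at least $1/2$ to the increasing event that some $A$-chain consists of $+$ spins. So $\sigma^Z$ has such a chain with probability at least $1/2$.

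Each vertex of this chain lies in $V\setminus Z$. By \eqref{eq:Z}, neither it nor any of its neighbors is in $X$. Thus the vertices of the chain, and all their neighbors in $\Pi$, are $+$ in $\sigma^Y$. Inserting common neighbors turns the chain into a $+$ path of $\sigma^Y$ that starts in $Q$ and covers a distance at least $n-2\geq k$. Removing the conditioning on $A$, we get $p\geq(1-p)/2$, as required.
\end{proof}

\section{Two estimates at the critical point}\label{sec:crit}

In this section $\G$ is the nearest-neighbor lattice $\Z^d$, $d\geq4$ and $\beta=\beta_c$. Constants depend only on $d$. The zero-field Gibbs measure is unique \cite{ADS15}. Since the minus phase is left-continuous in $h$, it follows that
\begin{equation}\label{eq:cont}
\lim_{h\uparrow0}\langle\sigma_0\rangle_{\beta_c,h}=0.
\end{equation}

We recall some known facts about the critical zero-field model. Let $\mathbf e_1$ be the first unit vector. By the Messager--Miracle-Sol\'e inequalities \cite{MMS77}, $G(n\mathbf e_1)$ is nonincreasing in $n\geq0$ and
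\begin{equation}\label{eq:mms}
G(\|x\|_1\mathbf e_1)\leq G(x)\leq G(|x|\mathbf e_1).
\end{equation}
The infrared bound \cite{FSS76} and the lower bound of Duminil-Copin and Panis \cite[Theorem 1.4]{DCP25} give
\begin{equation}\label{eq:ir}
\frac{c}{|x|^{d-2}\log|x|}\leq G(x)\leq\frac{C}{|x|^{d-2}},\qquad|x|\geq2.
\end{equation}
Let $U_4$ be the fourth joint cumulant of the spins. Aizenman's tree diagram bound \cite{Aiz82} states that
\begin{equation}\label{eq:tree}
|U_4(x_1,x_2,x_3,x_4)|\leq2\sum_{y\in\Z^d}\prod_{j=1}^4G(y-x_j).
\end{equation}
When $d=4$ and the four points are at mutual distances larger than $L$, Aizenman and Duminil-Copin \cite[Theorem 1.3]{ADC21} proved that the factor $2$ in \eqref{eq:tree} can be replaced by
\begin{equation}\label{eq:delta}
\delta_L:=C\Big(\sum_{|x|\leq L}G(x)^2\Big)^{-c}.
\end{equation}
By \cite[Theorem 1.8]{DCP25}, $\sum_xG(x)^2=\infty$ when $d=4$, so $\delta_L\to0$ as $L\to\infty$.

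Let $\ell$ be a power of $2$. For $i\in\Z^2$, define the \emph{block}
\[B_i:=\ell\,(i,0,\dots,0)+\{0,\dots,\ell-1\}^d.\]
Repeated halving divides a block into \emph{dyadic cubes} $Q$, with side-lengths $r(Q)\in\{1,2,4,\dots,\ell\}$. Set
\[w(Q):=(r(Q)/\ell)^{d-3/2}.\]
A probability measure $\rho$ on a block is \emph{spread} if $\rho(Q)\leq2w(Q)$ for every dyadic cube $Q$. For finite $F\subset\Z^d$, let
\[u_F(x):=\langle\sigma_x\mid\sigma_F\equiv+1\rangle_{\beta_c,0}.\]
Our first estimate bounds this induced magnetization from below.

\begin{proposition}\label{prop:ind}
There is an infinite set $\mathcal L$ of powers of $2$, and there are numbers $\kappa_\ell\geq c$ for $\ell\in\mathcal L$, with $\kappa_\ell\to\infty$ if $d=4$, such that the following holds. If $\ell\in\mathcal L$, if $\rho$ and $\rho'$ are spread measures on two blocks with nearest-neighbor indices, and if the finite set $F$ contains the support of $\rho$, then
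\[\sum_x\rho'(x)u_F(x)\geq\kappa_\ell/\ell.\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:LY} in the Appendix, for all $t\geq0$,
\begin{equation}\label{eq:LY}
\sum_x\rho'(x)u_F(x)\geq at-bt^3/6,
\end{equation}
where
\[
a:=\sum_{x,y}\rho'(x)\rho(y)G(x-y),\qquad b:=\sum_{x,y_1,y_2,y_3}\rho'(x)\rho(y_1)\rho(y_2)\rho(y_3)\,|U_4(x,y_1,y_2,y_3)|.
\]

We first choose the scales. Let $\gamma_j:=2^{j(d-2)}G(2^j\mathbf e_1)$, so that $c/(j+1)\leq\gamma_j\leq C$ by \eqref{eq:ir}. Given a large integer $k_0$, let $k$ maximize $\gamma_j2^{-|j-k_0|/4}$ over $j\geq0$. Then $|k-k_0|\leq C\log k_0$, and the triangle inequality gives
\begin{equation}\label{eq:reg}
\gamma_j\leq2^{|j-k|/4}\gamma_k,\qquad\forall j\geq0.
\end{equation}
Let $\mathcal L$ consist of the numbers $\ell=2^{k-d}$ with $k>d$ satisfying \eqref{eq:reg}. We have just seen that it is infinite. For such $\ell$, put $g:=G(2^k\mathbf e_1)$. Points of the two blocks are at $\ell^1$ distance at most $(d+1)\ell\leq2^k$, so $a\geq g$ by \eqref{eq:mms}.

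We turn to $b$. By \eqref{eq:mms} and \eqref{eq:reg},
\[
G(x)\leq Cg\,s^{2-d}\max\{s,1/s\}^{1/4},\qquad s:=(1+|x|)/\ell .
\]
A spread measure gives mass at most $C(r/\ell)^{d-3/2}$ to any ball of radius $r\geq1$. Hence, for $r\leq C\ell$, the points at distance of order $r$ from $y$ contribute at most $Cg(r/\ell)^{1/4}$ to the convolution $G*\rho(y)$. Summing over dyadic $r$, and using the bound on $G$ directly when $y$ is far from the blocks, we get
\[
G*\rho(y)+G*\rho'(y)\leq Cg\,(1+|y-y_0|/\ell)^{9/4-d},
\]
where $y_0$ is any fixed point of one of the two blocks. Since $3(d-9/4)>d$, it follows that
\begin{equation}\label{eq:conv}
\sum_y\big(G*\rho(y)+G*\rho'(y)\big)^m\leq Cg^m\ell^d,\qquad m=3,4.
\end{equation}
Together with \eqref{eq:tree}, this gives $b\leq Cg^4\ell^d$.

When $d=4$ we can do better. Fix $L$. By \eqref{eq:delta} and \eqref{eq:conv}, the quadruples with mutual distances larger than $L$ contribute at most $C\delta_Lg^4\ell^4$ to $b$. In any other quadruple, some point is within distance $L$ of another. Apply \eqref{eq:tree}, bound the factor $G$ attached to that point by $1$, and sum over its position. A spread measure has atoms of size at most $2\ell^{-5/2}$, so by \eqref{eq:conv} with $m=3$ these quadruples contribute at most $CL^4\ell^{-5/2}g^3\ell^4$. By \eqref{eq:ir}, $\ell^{-5/2}=o(g)$ as $\ell\to\infty$. Letting $\ell\to\infty$ and then $L\to\infty$ shows that $b=o(g^4\ell^4)$, uniformly in $\rho$ and $\rho'$.

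In summary, $b\leq\zeta_\ell\,g^4\ell^d$ with $0<\zeta_\ell\leq C$, and $\zeta_\ell\to0$ if $d=4$. Take $t^2=3/(\zeta_\ell\,g^3\ell^d)$ in \eqref{eq:LY}. Using $g\leq C\ell^{2-d}$, we obtain
\[
\sum_x\rho'(x)u_F(x)\geq\frac{tg}{2}=\frac{\sqrt3}{2}\,(\zeta_\ell\,g\,\ell^d)^{-1/2}\geq\frac{c\,\zeta_\ell^{-1/2}}{\ell}.\qedhere
\]
\end{proof}

Our second estimate concerns the fluctuations of the magnetization in many blocks at once. Recall that $M_Q=\sum_{x\in Q}\sigma_x$, and define
\[
X_Q:=\frac{M_Q}{r(Q)^{(d+2)/2}},\qquad N_i:=\max_{Q\subset B_i\text{ dyadic}}\Big(\frac{r(Q)}{\ell}\Big)^{1/4}|X_Q|.
\]
The blocks will be indexed by the following subsets of $\Z^2$. The only \emph{$0$-tree rooted at $i$} is $\{i\}$. For $n\geq1$, an \emph{$n$-tree rooted at $i$} is the union of an $(n-1)$-tree rooted at $i$ and an $(n-1)$-tree rooted at some $i'$ with $|i'-i|=4^n$. A subset of $\Z^2$ is $*$-connected if it is connected by steps of $\ell^\infty$ length one.

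\begin{lemma}\label{lem:trees}
\begin{itemize}
\item[(i)] There are at most $C^{2^n}$ $n$-trees with a given root.
\item[(ii)] An $n$-tree $I$ has $2^n$ points, at mutual distances at least $2$, and $\sum_{j\in I\setminus\{i\}}|i-j|^{-2}\leq1$ for each $i\in I$.
\item[(iii)] If $\Gamma\subset\Z^2$ is $*$-connected with diameter at least $2\cdot4^n$, then each $i\in\Gamma$ is the root of an $n$-tree contained in $\Gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
The number $T_n$ in (i) satisfies $T_n\leq8\cdot4^nT_{n-1}^2$, so $2^{-n}\log T_n$ is bounded. An $(m-1)$-tree lies within distance $4^m/3$ of its root, so the two halves of an $m$-tree are at distance at least $4^m/3>1$. The sum in (ii) is therefore at most $\sum_{m\geq1}2^{m-1}\cdot9\cdot16^{-m}<1$. For (iii), note that for each $i\in\Gamma$ and $m\leq n$, the set $\Gamma$ contains a point at distance exactly $4^m$ from $i$, and use induction.
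\end{proof}

\begin{proposition}\label{prop:exp}
There exists $C_0=C_0(d)$ such that for each $\ell$, each $h$ with $|\langle\sigma_0\rangle_{\beta_c,h}|\leq\ell^{-(d-2)/2}$ and each $n$-tree $I$,
\[\Big\langle\exp\Big[\sum_{i\in I}N_i\Big]\Big\rangle_{\beta_c,h}\leq C_0^{2^n}.\]
\end{proposition}
\begin{proof}
Let $f:\Z^d\to\mathbb{R}$ have finite support. In finite volume, the second derivative of $t\mapsto\log\langle\exp[t\sum_xf_x\sigma_x]\rangle$ is the variance of $\sum_xf_x\sigma_x$ in an inhomogeneous field. Bounding it by Proposition \ref{prop:dss} and passing to the limit gives
\begin{equation}\label{eq:subg}
\log\Big\langle\exp\Big[\sum_xf_x\sigma_x\Big]\Big\rangle_{\beta_c,h}\leq|\langle\sigma_0\rangle_{\beta_c,h}|\sum_x|f_x|+\frac12\sum_{x,y}|f_x||f_y|G(x-y).
\end{equation}

For each $i\in I$, choose a dyadic cube $Q_i\subset B_i$ and $s_i\in\{-1,0,1\}$. We apply \eqref{eq:subg} to $\sum_is_iX_{Q_i}$. The coefficients of $X_{Q_i}$ sum to at most $\ell^{(d-2)/2}$, so the first term is at most $2^n$. In the second term, by \eqref{eq:ir}, the pairs within one cube contribute at most $C$. The pairs in $Q_i\times Q_j$ with $i\neq j$ contribute at most $C\ell^{d-2}(\ell|i-j|)^{2-d}\leq C|i-j|^{-2}$. By Lemma \ref{lem:trees}(ii),
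\begin{equation}\label{eq:choice}
\Big\langle\exp\Big[\sum_{i\in I}s_iX_{Q_i}\Big]\Big\rangle_{\beta_c,h}\leq C^{2^n}.
\end{equation}

Define $m(Q)$ by $r(Q)=2^{-m(Q)}\ell$. Since $2^{-m/4}|X|\leq\max\{|X|-dm,0\}+C$ for all $m\geq0$ and real $X$, we have
\[
e^{N_i}\leq C\Big(1+\sum_{Q\subset B_i\text{ dyadic}}e^{-d\,m(Q)}\big(e^{X_Q}+e^{-X_Q}\big)\Big).
\]
There are $2^{dm}$ cubes with $m(Q)=m$, so the coefficients on the right have a bounded sum. Multiply over $i\in I$, expand the product, and apply \eqref{eq:choice} to each term.
\end{proof}

\section{Proof of the main results}\label{sec:pf}

We need the sharpness of the percolation transition in $h$. For $\mathbb{T}\times\Z$ this was observed in \cite[Proposition 5]{JL25}. We include the short derivation from \cite{DCRT19}.

\begin{proposition}\label{prop:sharp}
If $\beta\in[0,\beta_c(\G))$ and $h<-h_c(\beta)$, then $P_{\beta,h}(\mathcal C_k(0))$ decays exponentially in $k$.
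\end{proposition}
\begin{proof}
Let $H_n$ be the event that a $+$ path joins $0$ to the sphere of radius $n$ for the graph distance $\|\cdot\|$. Let $\theta_n(h):=P_{\beta,h}(H_n)$ for $n\geq1$, and $\theta_0:=1$. The marginal of $P_{\beta,h}$ on the ball of radius $n$ is monotonic. So \cite[Theorem 1.1]{DCRT19} gives
\[\theta_n(1-\theta_n)\leq\sum_x\pi_x\,\langle\sigma_x;\mathbf 1_{H_n}\rangle_{\beta,h}\]
for any algorithm that determines $H_n$ by revealing spins one at a time, where $\pi_x$ is the probability that $\sigma_x$ is revealed.

For $1\leq m\leq n$, use the algorithm that explores, inside the ball, the $+$clusters of the sphere of radius $m$. It reveals $x$ only if $x$ is on that sphere or a neighbor of $x$ is joined to it by a $+$ path. Hence $\pi_x\leq D\theta_j$ with $j=\max\{|\|x\|-m|-1,0\}$. Average over $m$, and use the equality in \eqref{eq:diff}, which is valid for all $h$. Since $1-\theta_n$ is bounded below by finite energy, on any compact interval of values of $h$ we get
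\[\theta_n'\geq c\,\frac{n}{\sum_{j<n}\theta_j}\,\theta_n,\]
with $c$ depending on the interval. By \cite[Lemma 3.1]{DCRT19}, this inequality yields a threshold below which $\theta_n$ decays exponentially and above which $\lim_n\theta_n>0$. If the interval contains $-h_c(\beta)$ in its interior, the threshold must equal $-h_c(\beta)$. Finally, $\|\cdot\|$ and $|\cdot|$ are comparable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $\beta=0$, the inequality $h_c(0)>0$ follows from \cite{CR85}, because $\G$ contains the cubic lattice. Let $\beta\in(0,\beta_c)$, so that $P^0_\beta=P_{\beta,0}$. Take $\eps$ from Proposition \ref{prop:cross} and $c_0$ from Proposition \ref{prop:thin}. These two propositions give
\[P_{\beta,-c_0\eps}(\mathcal C_k(0))\geq ck^{-3},\qquad\forall k\geq2.\]
By Proposition \ref{prop:sharp}, we must have $h_c(\beta)\geq c_0\eps>0$.

The rest of the argument applies to any $\beta$ with $h_c(\beta)>0$. Let $|h|<h_c(\beta)$. The minus phase $P_{\beta,h}$ is ergodic, so it almost surely has an infinite $+$cluster. Every Gibbs measure with parameters $(\beta,h)$ dominates the minus phase, so it has one too. The same holds with $-h$ in place of $h$, and flipping all spins gives an infinite $-$cluster. For translation invariant Gibbs measures, uniqueness of each infinite cluster follows from finite energy and the theorem of Burton and Keane \cite{BK89}.
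\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
It suffices to prove that $h_c(\beta_c)>0$. Indeed, Lemma \ref{lem:lip} and Theorem \ref{thm1} then give $h_c(\beta)>0$ for all $\beta<\beta_c+h_c(\beta_c)/(2d)$, and coexistence follows as in the previous proof.

For $\ell\in\mathcal L$, let $K:=\kappa_\ell$ if $d=4$ and $K:=\kappa_\ell\,\ell^{1/4}$ if $d\geq5$. By Proposition \ref{prop:ind}, $K\to\infty$ as $\ell\to\infty$. In both cases $\kappa_\ell\,\ell^{1/2}r^{(d-5)/2}\geq K(\ell/r)^{1/4}$ for $1\leq r\leq\ell$. By the definition of $N_i$, this implies
\begin{equation}\label{eq:MQ}
|M_Q|\leq\frac{\kappa_\ell\,\ell^{d-1}}{K}\,w(Q)\,N_i\qquad\text{for each dyadic cube }Q\subset B_i.
\end{equation}
Fix a large $\ell\in\mathcal L$, to be specified at the end. By \eqref{eq:cont}, we can choose $h<0$ to which Proposition \ref{prop:exp} applies. We work under $P:=P_{\beta_c,h}$ and suppose, for a contradiction, that almost surely there is no infinite $+$cluster.

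\emph{Step 1: exploration.} Let $W$ be the union of the nine blocks $B_i$ with $|i|\leq1$. Let $A$ be the union of $W$ and the set of vertices joined to $\partial W$ by a $+$ path in $\Z^d\setminus W$. By assumption, $F:=A\cup\partial A$ is almost surely finite. The event that $A$ takes a given value depends only on the spins in the corresponding set $F$, and it forces $\sigma_{\partial A}\equiv-1$. By the Markov property, monotonicity in $h$ and spin-flip symmetry,
\begin{equation}\label{eq:cond}
\langle\sigma_x\mid A\rangle_{\beta_c,h}\leq-u_F(x),\qquad\forall x\notin F.
\end{equation}

\emph{Step 2: thin and thick blocks.} Call $i\in\Z^2$ \emph{thin} if $F\cap B_i$ can be covered by disjoint dyadic cubes $Q_1,\dots,Q_m\subset B_i$ with $\sum_jw(Q_j)\leq1/2$. Call it \emph{thick} otherwise. These notions depend only on $A$.

Suppose that $i$ is thin, and let $U:=B_i\setminus\bigcup_jQ_j$. Since $|Q|/\ell^d\leq w(Q)$, we have $|U|\geq\ell^d/2$, and the uniform measure on $U$ is spread. In particular, $i$ is thick whenever $B_i\subset F$.

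Suppose that $i$ is thick. Then $F\cap B_i$ carries a spread measure, by Frostman's argument. Namely, apply the max-flow min-cut theorem to the tree of dyadic cubes of $B_i$ that meet $F$, with capacity $w(Q)$ at $Q$. Every cut has capacity more than $1/2$. So there is a measure on $F\cap B_i$ with total mass more than $1/2$ that gives mass at most $w(Q)$ to each $Q$, and we normalize it.

Call $i$ a \emph{frontier index} if it is thin and has a thick nearest neighbor. For such $i$, take $U$ as above, chosen as a function of $A$. Proposition \ref{prop:ind} and \eqref{eq:cond} give
\[
\langle-M_U\mid A\rangle_{\beta_c,h}\geq\sum_{x\in U}u_F(x)\geq\tfrac12\kappa_\ell\,\ell^{d-1}.
\]
On the other hand, $M_U=M_{B_i}-\sum_jM_{Q_j}$, so \eqref{eq:MQ} gives $|M_U|\leq\frac32\kappa_\ell\,\ell^{d-1}N_i/K$. Therefore
\begin{equation}\label{eq:front}
\langle N_i\mid A\rangle_{\beta_c,h}\geq K/3\qquad\text{for each frontier index }i.
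\end{equation}

\emph{Step 3: a Peierls estimate.} For an $n$-tree $I$, let $E_I$ be the event that all its points are frontier indices. This event is determined by $A$. By \eqref{eq:front}, the conditional Jensen inequality and Proposition \ref{prop:exp},
\[
P(E_I)\,e^{2^nK/3}\leq\Big\langle\exp\Big[\sum_{i\in I}\langle N_i\mid A\rangle_{\beta_c,h}\Big]\Big\rangle_{\beta_c,h}\leq C_0^{2^n}.
\]

The thick indices form a finite subset of $\Z^2$ that contains $\{|i|\leq1\}$. Consider its nearest-neighbor component containing the origin. Let $\Gamma$ be the set of neighbors of this component that lie in the infinite component of its complement. Then $\Gamma$ consists of frontier indices, and it is $*$-connected (see, e.g., \cite{Tim13}). It contains a point $(v,0)$ with $v\geq2$ and a point of the negative first axis, so its diameter is at least $v$.

Choose $n\geq0$ with $2\cdot4^n\leq v<2\cdot4^{n+1}$. By Lemma \ref{lem:trees}(iii), $E_I$ occurs for some $n$-tree $I$ rooted at $(v,0)$. A union bound and Lemma \ref{lem:trees}(i) give
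\[
1\leq\sum_{n\geq0}2\cdot4^{n+1}\big(C\,C_0\,e^{-K/3}\big)^{2^n}.
\]
The constants here depend only on $d$, so this is false once $\ell\in\mathcal L$ is large enough. For such $\ell$ and the corresponding $h<0$, an infinite $+$cluster exists with positive probability. Hence $h_c(\beta_c)\geq|h|>0$.
\end{proof}

\appendix
\section*{Appendix: A Lee--Yang inequality}
\setcounter{section}{1}\setcounter{theorem}{0}

We prove the inequality \eqref{eq:LY}, keeping the notation of Section \ref{sec:crit}.

\begin{lemma}\label{lem:LY}
Let $F\subset\Z^d$ be finite and let $\rho\geq0$ be supported in $F$. For all $x\in\Z^d$ and $t\geq0$,
\[
u_F(x)\geq t\sum_y\rho(y)G(x-y)+\frac{t^3}{6}\sum_{y_1,y_2,y_3}\rho(y_1)\rho(y_2)\rho(y_3)\,U_4(x,y_1,y_2,y_3).
\]
\end{lemma}
\begin{proof}
Work in a finite box $\Lambda\supset F\cup\{x\}$ with free boundary conditions, and let $\varphi(z)$ be the mean of $\sigma_x$ in the field $z\rho$. For real $t$, $\varphi(t)$ is an average of zero-field conditional means of $\sigma_x$ given $\sigma_F$. So it is at most the conditional mean given $\sigma_F\equiv+1$. It is therefore enough to show that
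\begin{equation}\label{eq:taylor}
\varphi(t)\geq\varphi'(0)\,t+\varphi'''(0)\,t^3/6,\qquad\forall t\geq0,
\end{equation}
since the right-hand side converges to that of the lemma as $\Lambda\uparrow\Z^d$. In proving \eqref{eq:taylor} we may assume, by continuity, that $\rho>0$ on all of $\Lambda$.

The Lee--Yang theorem \cite{LY52} states that the partition function does not vanish when all fields have positive real part. So $\varphi$ is analytic in $\{\operatorname{Re}z>0\}$. Adding a further field $\lambda$ at $x$ multiplies the partition function by $\cosh\lambda+\varphi(z)\sinh\lambda$. Hence $\varphi(z)\neq-\coth\lambda$ whenever $\operatorname{Re}z>0$ and $\operatorname{Re}\lambda>0$. The excluded values fill the open left half-plane except for the point $-1$. Since $\varphi$ is continuous and $\varphi(0)=0$, it follows that $\operatorname{Re}\varphi\geq0$ on $\{\operatorname{Re}z>0\}$.

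The function $\varphi$ is also odd, real on the real axis and analytic at $0$. Its Herglotz--Nevanlinna representation therefore has the form
\[
\varphi(z)=a_0z+\int\frac{z}{z^2+s^2}\,\mu(ds),
\]
where $a_0\geq0$ and $\mu$ is a positive measure supported away from $0$. Thus $\varphi(t)/t$ is a convex function of $t^2$. It lies above its tangent at $0$, which is \eqref{eq:taylor}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aiz82} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II. \emph{Comm. Math. Phys.} 86 (1982), 1--48.
\bibitem{ABF87} M. Aizenman, D. J. Barsky and R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987), 343--374.
\bibitem{ABL87} M. Aizenman, J. Bricmont and J. L. Lebowitz. Percolation of the minority spins in high-dimensional Ising models. \emph{J. Stat. Phys.} 49 (1987), 859--865.
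\bibitem{ADC21} M. Aizenman and H. Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models. \emph{Ann. of Math.} 194 (2021), 163--235.
\bibitem{ADS15} M. Aizenman, H. Duminil-Copin and V. Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334 (2015), 719--742.
\bibitem{AG91} M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991), 817--835.
\bibitem{BLM87} J. Bricmont, J. L. Lebowitz and C. Maes. Percolation in strongly correlated systems: the massless Gaussian field. \emph{J. Stat. Phys.} 48 (1987), 1249--1268.
\bibitem{BK89} R. M. Burton and M. Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121 (1989), 501--505.
\bibitem{CR85} M. Campanino and L. Russo. An upper bound on the critical percolation probability for the three-dimensional cubic lattice. \emph{Ann. Probab.} 13 (1985), 478--491.
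\bibitem{CNPR76} A. Coniglio, C. R. Nappi, F. Peruggi and L. Russo. Percolation and phase transitions in the Ising model. \emph{Comm. Math. Phys.} 51 (1976), 315--323.
\bibitem{DSS23} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186 (2023), 477--492.
\bibitem{DPR18} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez. The sign clusters of the massless Gaussian free field percolate on $\Z^d$, $d\geq3$ (and more). \emph{Comm. Math. Phys.} 362 (2018), 513--546.
\bibitem{DCP25} H. Duminil-Copin and R. Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. \emph{Comm. Math. Phys.} 406 (2025). arXiv:2404.05700.
\bibitem{DCRT19} H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019), 75--99.
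\bibitem{FV18} S. Friedli and Y. Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2018.
\bibitem{FSS76} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976), 79--95.
\bibitem{Gal79} D. Gale. The game of Hex and the Brouwer fixed-point theorem. \emph{Amer. Math. Monthly} 86 (1979), 818--827.
\bibitem{Hig93} Y. Higuchi. Coexistence of infinite $(*)$-clusters II. Ising percolation in two dimensions. \emph{Probab. Theory Related Fields} 97 (1993), 1--33.
\bibitem{JL25} J. Jiang and S. Lang. Percolation of both signs in a triangular-type 3D Ising model above $T_c$. arXiv:2503.21147 (2025).
\bibitem{JL26} J. Jiang and S. Lang. Coexistence of infinite clusters for percolation and Ising model on $\Z^d$. arXiv:2609.29806 (2026).
\bibitem{LY52} T. D. Lee and C. N. Yang. Statistical theory of equations of state and phase transitions. II. Lattice gas and Ising model. \emph{Phys. Rev.} 87 (1952), 410--419.
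\bibitem{MMS77} A. Messager and S. Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17 (1977), 245--262.
\bibitem{Rat15} B. R\'ath. A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron. Commun. Probab.} 20 (2015), no. 3.
\bibitem{Tim13} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013), 475--480.
\bibitem{ZCLFD26} J. Zhu, T. Chen, Z. Li, S. Fang and Y. Deng. Percolation in the three-dimensional Ising model. arXiv:2604.05772 (2026).
\end{thebibliography}

\end{document}
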